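% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=1200
\NoBlackBoxes
\define\im{\operatorname{Im}}
\define\re{\operatorname{Re}}
\define\rk{\operatorname{rank}}
\define\Hom{\operatorname{Hom}}
\topmatter
\title Disjoint Occurrence for Strong Rayleigh Measures and the Symmetric Exclusion Process\endtitle
\rightheadtext{Disjoint Occurrence}
\abstract We prove that every strong Rayleigh measure satisfies the van den Berg--Kesten inequality for increasing events. This applies to the symmetric exclusion process at fixed times and to its extremal stationary distributions. The proof is based on a construction of Bridgeland stability conditions from stable multi-affine polynomials.
\endabstract
\endtopmatter

\heading 1. Introduction\endheading

Let $S$ be a countable set, and let $p(x,y)=p(y,x)$ be the transition probabilities of an irreducible Markov chain on $S$. In the symmetric exclusion process $\eta_t$ on $\{0,1\}^S$, the coordinates at $x$ and $y$ are exchanged at rate $p(x,y)$, independently for distinct pairs $\{x,y\}$. The extremal stationary distributions $\mu_\alpha$ are indexed by the harmonic functions $\alpha:S\to[0,1]$. One obtains $\mu_\alpha$ by starting from the product measure with marginals $\alpha$ and letting $t\to\infty$; see Chapter VIII of Liggett (1985).

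Much of what is known about these distributions comes from negative dependence. A probability measure $\mu$ on $\{0,1\}^n$, with generating polynomial $Q(z)=E^\mu\prod_xz_x^{\eta(x)}$, is strong Rayleigh if
$$\frac{\partial Q}{\partial z_x}\frac{\partial Q}{\partial z_y}\geq Q\frac{\partial^2Q}{\partial z_x\partial z_y}\quad\text{on }\Bbb R^n,\qquad x\neq y.\tag 1.1$$
Br\"and\'en (2007) showed that this holds exactly when $Q$ is stable, meaning that it has no zero with all coordinates in the open upper half plane. A measure on $\{0,1\}^S$ is strong Rayleigh if its finite dimensional marginals are. Borcea, Br\"and\'en and Liggett (2009) proved that the exclusion process preserves this property, and that the property implies negative association. Liggett (2009) used it to derive Poisson and normal limit theorems.

Negative association compares increasing events that are determined by two fixed disjoint sets of sites. In percolation and its relatives, one needs to let these sets depend on the configuration. Identify $\eta$ with its set of occupied sites. Increasing events $A_1,\dots,A_m$ occur disjointly on the set
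$$A_1\square\cdots\square A_m=\{\eta:\eta\text{ contains disjoint sets }K_1\in A_1,\dots,K_m\in A_m\}.$$
The BK inequality of van den Berg and Kesten (1985) states that
$$\mu(A\square B)\leq\mu(A)\mu(B)\tag 1.2$$
for increasing $A,B$ when $\mu$ is a product measure. Reimer (2000) extended it to arbitrary events. Inequality (1.2) implies negative association, but the converse is false (Markstr\"om (2010)).

For dependent measures, (1.2) has been established in particular models. These include uniform subsets of fixed size, with their weighted versions and products (van den Berg and Jonasson (2012)), pivotal sampling (Jonasson (2013)), and the antiferromagnetic Curie--Weiss model (van den Berg and Gandolfi (2013)). Benjamini, Lyons, Peres and Schramm (2001) conjectured it for uniform spanning trees, and Lyons (2003, Section 9) asked about determinantal measures. Merkl and Rolles (2013) and Goldman (2019) obtained partial results on his question. Van den Berg and Jonasson pointed out that the methods based on zeros of generating polynomials had not reached the BK property, and that its place in a general theory of negative dependence was unclear. Our main result is that stability alone implies it.

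\proclaim{Theorem 1} Let $\mu$ be a strong Rayleigh measure on $\{0,1\}^S$, with $S$ finite or countable. Then for all increasing Borel sets $A_1,\dots,A_m$,
$$\mu(A_1\square\cdots\square A_m)\leq\prod_{j=1}^m\mu(A_j).$$
\endproclaim

When $S$ is infinite, the sets $K_j$ may be infinite. The event on the left is then analytic, and so is measurable for the completion of $\mu$.

\proclaim{Theorem 2} If the symmetric exclusion process has a strong Rayleigh initial distribution, for instance a point mass or a product measure, then the conclusion of Theorem 1 holds for the distribution of $\eta_t$ for every $t$. It also holds for every extremal stationary distribution $\mu_\alpha$.
\endproclaim

Here are two applications, valid for any of these measures. Give $S$ a graph structure, and let $W$ be the largest number of vertex disjoint occupied paths that join two given sets. Then
$$P(W\geq j+k)\leq P(W\geq j)P(W\geq k).$$
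Next, let $A_1,A_2,\dots$ be increasing events with $\sum_jP(A_j)=\lambda<\infty$, and let $W'$ be the largest number of them that occur disjointly. Then $P(W'\geq k)\leq\lambda^k/k!$, however much the events overlap.

Uniform spanning trees and forests, and all determinantal measures whose kernel is a Hermitian positive contraction, are strong Rayleigh. So the conjecture and the question above are special cases of Theorem 1. Reimer's theorem is another, since a variable with finitely many values can be coded by a block of sites exactly one of which is occupied. But the strong Rayleigh class goes well beyond measures that are built from matrices. For example, it contains the uniform distribution on the bases of the V\'amos matroid (Wagner and Wei (2009)), although no power of the corresponding polynomial is the determinant of a positive semidefinite linear pencil (Br\"and\'en (2011)). The proof must therefore work directly from the location of the zeros.

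The idea is to represent an increasing event $A$ by a subobject $I_A$ of an object $O$, in an abelian category that carries a real valued dimension, so that $\dim I_A=1-\mu(A)$. The subobject $I_B$ can be moved in an algebraic family. Disjoint witnesses survive the motion, which gives $\dim(I_A+I_B)\leq1-\mu(A\square B)$ in general position. On the other hand, in general position $I_A$ and $I_B$ behave at least as well as independent events, so that $\dim(I_A+I_B)\geq1-\mu(A)\mu(B)$ up to a small error. The main work is to produce the category. It is the heart of a stability condition in the sense of Bridgeland (2007), and we show in Theorem 3.1 that every stable multi-affine polynomial with no zeros on the distinguished boundary gives rise to such a condition.

Several ingredients have precedents. The use of two relative positions of a tensor product basis goes back to Reimer's proof, though his theorem is not used. The induction in Proposition 4.1 is that of Feder and Mihail (1992). The step from $n-1$ to $n$ variables in Section 5 is related to the gluing construction of Collins and Polishchuk (2010) and the product construction of Liu (2021). A connection between stability conditions and interlacing polynomials, with a convexity principle close to Proposition 5.2, appears in Li (2025).

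Section 2 contains two facts about strong Rayleigh measures. In Section 3 we state Theorem 3.1 and obtain the dimension function from it. Theorems 1 and 2 are proved in Section 4. Section 5 gives the proof of Theorem 3.1, for which the only deep result quoted is Bridgeland's deformation theorem.

\heading 2. Strong Rayleigh measures and phase functions\endheading

The strong Rayleigh property is preserved by conditioning on the values of some of the coordinates. We will apply the next statement to such conditioned measures.

\proclaim{Proposition 2.1} If $\mu$ is strong Rayleigh on $\{0,1\}^n$, $n\geq1$, and $A$ is increasing, then $Cov(1_A,\eta(x))\geq0$ for some $x$.
\endproclaim

\demo{Proof} By Theorem 4.2 of Borcea, Br\"and\'en and Liggett (2009), $\mu$ is the marginal on the first $n$ coordinates of a strong Rayleigh measure on $\{0,1\}^{2n}$ that has exactly $n$ particles. This measure is negatively associated by their Theorem 4.9. Therefore
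$$\sum_{x\leq n}Cov(1_A,\eta(x))=-\sum_{x>n}Cov(1_A,\eta(x))\geq0.\qed$$
\enddemo

Give $\Cal K_n=(\Bbb R^2)^{\otimes n}$ its Euclidean norm. For $\theta\in\Bbb R^n$, consider the unit vector
$$v(\theta)=\bigotimes_{x=1}^n(\cos\pi\theta_x,\sin\pi\theta_x).$$
If $Z:\Cal K_n\to\Bbb C$ is real linear, we write $Z(\theta)$ for $Z(v(\theta))$. Say that $Z$ is {\it admissible} if there is a continuous function $\phi_Z$ on $\Bbb R^n$ such that
$$Z(\theta)\in(0,\infty)e^{i\pi\phi_Z(\theta)}\quad\text{and}\quad\phi_Z(\theta+1_x)=\phi_Z(\theta)+1\quad\text{for all }x,$$
where $1_x$ is the $x$th coordinate vector. The phase function $\phi_Z$ is regarded as part of the data, and $e^{i\pi t}Z$ is given the phase function $\phi_Z+t$. Let $\Omega_n$ be the set of admissible functionals, with the topology of uniform convergence of $Z(\theta)$ and $\phi_Z(\theta)$.

As one coordinate of $\theta$ varies, $Z(\theta)$ traces an ellipse centered at the origin. Hence $\phi_Z$ is strictly increasing in each coordinate. Admissibility is preserved by any continuous deformation during which no $Z(\theta)$ vanishes. In particular, it is preserved by a linear change of variables with positive determinant in each factor $\Bbb R^2$.

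For a measure $\mu$ on $\{0,1\}^n$, define a real functional on $\Cal K_n$ by
$$P_\mu\bigg(\bigotimes_x(u_x,w_x)\bigg)=\sum_\eta\mu(\eta)\prod_xu_x^{1-\eta(x)}w_x^{\eta(x)}.$$
Call a strong Rayleigh measure {\it strict} if it has full support and $P_\mu=\im Z$ for some admissible $Z$.

\proclaim{Proposition 2.2} Every strong Rayleigh measure on $\{0,1\}^n$ is a limit of strict ones.
\endproclaim

\demo{Proof} Replace each coordinate, with a small probability, by a fair coin toss. This acts on each pair $(u_x,w_x)$ by a real matrix with positive determinant, and so preserves stability. We may therefore assume that $\mu$ has full support.

For $0<\epsilon\leq1$, let $Z_\epsilon$ be $i$ times the multilinear form obtained from $P_\mu$ by substituting $(u_x+i\epsilon w_x,w_x-i\epsilon u_x)$ for each pair. For real $(u,w)\neq0$,
$$\im\frac{w-i\epsilon u}{u+i\epsilon w}=-\frac{\epsilon(u^2+w^2)}{|u+i\epsilon w|^2}<0.$$
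Since $Q$ is real and stable, it has no zeros in the product of the lower half planes. So $Z_\epsilon(\theta)$ never vanishes. The form $Z_1=iQ(-i,\dots,-i)\prod_x(u_x+iw_x)$ is admissible, and hence so is every $Z_\epsilon$. As $\epsilon\downarrow0$, $\im Z_\epsilon\to P_\mu$. Thus for small $\epsilon$, a positive multiple of $\im Z_\epsilon$ equals $P_{\mu_\epsilon}$ for a probability measure $\mu_\epsilon$ with full support, and $\mu_\epsilon\to\mu$.

To check (1.1) for $\mu_\epsilon$, fix real values for all variables but two, and write the generating polynomial as $a+bz_x+cz_y+dz_xz_y$. We need $bc-ad\geq0$, which is clear if $c=d=0$. Otherwise the polynomial vanishes on a curve $z_y=-(a+bz_x)/(c+dz_x)$. In the coordinates $z=\tan\pi\theta$, the phase of $Z_\epsilon$ is an integer on this curve, and so is locally constant there. As the phase increases in both variables, the curve is decreasing. Its slope is $-(bc-ad)/(c+dz_x)^2$. \qed
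\enddemo

\heading 3. Stability conditions and dimensions\endheading

A Kronecker module $M$ is a pair of finite dimensional complex vector spaces, together with two linear maps $M^0\rightrightarrows M^1$. Its class is $[M]=(\dim M^1,\dim M^0)\in\Bbb R^2$. Let $V_j$ be the space of polynomials in $X$ of degree less than $j$. The {\it standard} Kronecker modules are
$$L_j=(V_j\rightrightarrows V_{j+1}),\qquad C_h=(\Bbb C[X]/h\rightrightarrows\Bbb C[X]/h),$$
where $j\geq1$, $h$ is a nonconstant monic polynomial, and the two maps are multiplication by $1$ and by $X$. If $h$ has degree $m<j$, multiplication by $h$ gives an exact sequence
$$0\to L_{j-m}\to L_j\to C_h\to0.\tag 3.1$$
For standard $M$, define $\theta(M)\in(0,\frac14]$ by requiring that $[M]$ be a positive multiple of $v(\theta(M))$.

From now on, a {\it module} is a finite dimensional module over the $n$th tensor power of the Kronecker algebra. It consists of a vector space at each vertex of an $n$-cube and two maps along each edge, with maps in different directions commuting. External tensor products $M_1\boxtimes\cdots\boxtimes M_n$ of Kronecker modules are examples. Let $D_n$ be the bounded derived category of modules. Dimension vectors assign to each $F\in D_n$ a class $[F]\in\Cal K_n$ with integer coordinates. It is additive on triangles, and $[\boxtimes_xM_x]=\otimes_x[M_x]$. We write $Z(F)$ for $Z([F])$.

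We recall some notions from Bridgeland (2007). A stability condition $(Z,\Cal P)$ on $D_n$ consists of a linear map $Z:\Cal K_n\to\Bbb C$, called the charge, and full additive subcategories $\Cal P(\phi)$, $\phi\in\Bbb R$. The nonzero objects of $\Cal P(\phi)$ are called semistable of phase $\phi$. The requirements are the following.

(i) $\Cal P(\phi+1)=\Cal P(\phi)[1]$, and $\Hom(\Cal P(\phi),\Cal P(\phi'))=0$ for $\phi>\phi'$.

(ii) Every nonzero $F$ has a Harder--Narasimhan filtration. That is, there are triangles $G_j\to F_j\to F_{j+1}$, $0\leq j<r$, with $F_0=F$, $F_r=0$, and $G_j$ semistable with strictly decreasing phases.

(iii) If $F$ is semistable of phase $\phi$, then $Z(F)\in(0,\infty)e^{i\pi\phi}$.

(iv) There is a $c>0$ such that $|Z(F)|\geq c\|[F]\|$ for all semistable $F$.

\noindent Condition (iv), the support property, is part of our definition. It implies that $|Z(F)|\geq c$ for semistable $F$.

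The filtration in (ii) is unique. We call $G_0$ the top factor of $F$, and write $\phi^+(F)$ and $\phi^-(F)$ for the largest and smallest phases. For an interval $I$, the category $\Cal P(I)$ of objects with all phases in $I$ is closed under extensions. The left orthogonals of $\Cal P(\leq\phi)$ and $\Cal P(<\phi)$ are $\Cal P(>\phi)$ and $\Cal P(\geq\phi)$ respectively. Each $\Cal P(\phi,\phi+1]$ is the heart of a t-structure. So it is a $\Bbb C$-linear abelian category, and its short exact sequences are the triangles with all three terms in it. The distance between two stability conditions is the supremum over $F$ of the differences between their values of $\phi^\pm(F)$. Continuity of a family refers to this distance together with the charge.

\proclaim{Theorem 3.1} For every $n\geq0$, there is a continuous family of stability conditions $\tau_Z=(Z,\Cal P_Z)$ on $D_n$, indexed by $Z\in\Omega_n$, with the following properties.

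(a) Replacing $Z$ by $e^{i\pi t}Z$ adds $t$ to all phases.

(b) If $M_1,\dots,M_n$ are standard, then $M_1\boxtimes\cdots\boxtimes M_n$ is semistable, with phase $\phi_Z(\theta(M_1),\dots,\theta(M_n))$.
\endproclaim

We postpone the proof to Section 5, and apply the theorem to a strict measure $\mu$. A partial configuration $\xi\in\{0,1,*\}^n$ will also denote the event that $\eta(x)=\xi(x)$ whenever $\xi(x)\neq*$. If $\xi(x)=*$, put $p_{\xi,x}=\mu(\eta(x)=1\mid\xi)>0$. Fix an integer $k\geq1$, and then an integer
$$N\geq2+k/\min_{\xi,x}p_{\xi,x}.$$
Given a family $f=(f_1,\dots,f_n)$ of monic polynomials of degree $k$, let $O_\xi$ be the external tensor product whose $x$th factor is
$$L_N\ \text{ if }\xi(x)=*,\qquad f_xL_{N-k}\ \text{ if }\xi(x)=0,\qquad C_{f_x}\ \text{ if }\xi(x)=1.$$
It is a subquotient of $O=L_N\boxtimes\cdots\boxtimes L_N$. If $\xi(x)=*$, let $O_\xi^{x,h}$ be the module obtained from $O_\xi$ by replacing its $x$th factor with $C_h$.

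\proclaim{Proposition 3.2} There are a heart $\Cal A\subset D_n$ and a function $\dim:\Cal A\to[0,\infty)$, additive on short exact sequences, such that the following statements hold for every $f$.

(a) All the modules $O_\xi$ and $O_\xi^{x,h}$ belong to $\Cal A$, and $\dim O_\xi=\mu(\xi)$.

(b) If $\xi(x)=*$ and $h$ has degree $m=\lfloor k/p_{\xi,x}\rfloor+1$, then the natural map $O_\xi\to O_\xi^{x,h}$ is a monomorphism in $\Cal A$.
\endproclaim

\demo{Proof} In each factor $\Bbb R^2$, make the change of variables
$$(b,a)\mapsto(u,w),\qquad u=b-a,\quad w=u+\frac{a-Nu}k.$$
Its determinant is $1/k>0$. It takes $[L_j]$ to $(1,1+(j-N)/k)$, and $[C_h]$ to $(0,\deg h/k)$. In particular, the classes of $L_N$, $L_{N-k}$ and $C_{f_x}$ go to $(1,1)$, $(1,0)$ and $(0,1)$. Since $\mu$ is strict, there is an admissible $Z$ whose imaginary part is $P_\mu$ composed with this change of variables. Then $\im Z(O_\xi)=\mu(\xi)$.

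On the box $[\theta(L_{N-k}),\frac14]^n$, each pair $(u_x,w_x)$ is nonzero and has nonnegative entries. So $\im Z>0$ there, because $\mu$ has full support. After adding an even integer to $\phi_Z$, we have $0<\phi_Z<1$ on this box. Take $\Cal A=\Cal P_Z(0,1]$ and $\dim=\im Z$. Part (a) follows from Theorem 3.1(b).

For (b), let $F$ be obtained from $O_\xi$ by replacing its $x$th factor with $L_{N-m}$. It is semistable, and its phase is in $(-1,1)$, since only one coordinate of $\theta$ has been decreased, and by less than one. Also
$$\im Z(F)=\mu(\xi)\Big(1-\frac mkp_{\xi,x}\Big)<0.$$
So the phase is in $(-1,0)$, and $F[1]\in\Cal A$. By (3.1) there is a triangle $O_\xi\to O_\xi^{x,h}\to F[1]$, and it is a short exact sequence in $\Cal A$. \qed
\enddemo

The map in (b) is not injective as a map of modules. It is the change of abelian category that makes it a monomorphism.

\heading 4. The BK inequality\endheading

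We keep the setting of Proposition 3.2. Dimensions, and sums, intersections and images of subobjects, are taken in $\Cal A$. The rank of a morphism is the dimension of its image. We will use repeatedly that a short exact sequence of modules, all of which lie in $\Cal A$, is also exact in $\Cal A$.

Division with remainder by $f_x$ splits each of the two vector spaces in $L_N$. This gives a decomposition $O=\bigoplus_{\eta\in\{0,1\}^n}O_\eta$ of the underlying vector spaces, in which the structure maps of $O$ send $O_\eta$ into $\bigoplus_{\eta'\leq\eta}O_{\eta'}$. So for an increasing event $A$,
$$I_A=I_A(f)=\bigoplus_{\eta\notin A}O_\eta\qquad\text{and}\qquad I_{A,\xi}=\bigoplus_{\eta\in\xi\setminus A}O_\eta$$
are submodules of $O$ and $O_\xi$ respectively. These submodules and the corresponding quotients are iterated extensions of the modules $O_\eta$, so they lie in $\Cal A$. Hence $I_A$ and $I_{A,\xi}$ are subobjects in $\Cal A$, and
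$$\dim I_A=1-\mu(A).\tag 4.1$$
If $A$ and $B$ are increasing, the exact sequence $0\to I_{A\cup B}\to I_A\oplus I_B\to I_{A\cap B}\to0$ shows that
$$I_A\cap I_B=I_{A\cup B},\qquad I_A+I_B=I_{A\cap B}.$$
For a set $K$ of sites, let $J_K(f)$ be the subobject associated with the event $\{\eta\supset K\}$. The last display gives
$$J_K(f)=\sum_{x\in K}J_{\{x\}}(f),\qquad I_A(f)=\bigcap_{K\in A}J_K(f).\tag 4.2$$
Here $J_{\{x\}}(f)$ is the image of multiplication by $f_x$ on the fixed object that has $L_{N-k}$ in position $x$ and $L_N$ elsewhere. Thus $J_K(f)$ is the image of a morphism that depends linearly on $(f_x,x\in K)$.

\proclaim{Proposition 4.1} Let $A$ be increasing, and let $U$ be any subobject of $O$. Then there is a choice of $f$ for which
$$\dim(U\cap I_A(f))\leq\Big(\mu(A^c)+\frac nk\Big)\dim U.$$
\endproclaim

\demo{Proof} For $R\subset\{1,\dots,N\}$, put $h_R=\prod_{c\in R}(X-c)$. Choose the $f_x$ independently, each being $h_R$ for a uniformly distributed set $R$ of size $k$. We prove the following by induction on the number $j$ of stars in $\xi$. If the $f_x$ with $\xi(x)\neq*$ are fixed, and $U$ is a subobject of $O_\xi$, then
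$$E\dim(U\cap I_{A,\xi})\leq\Big(\mu(A^c\mid\xi)+\frac jk\Big)\dim U,\tag 4.3$$
the expectation being over the remaining $f_x$. The case $j=n$ gives the proposition. If $j=0$, then $I_{A,\xi}$ is $0$ or $O_\xi$ according to whether $\xi\in A$ or not, and (4.3) is clear.

Let $j\geq1$. By Proposition 2.1 there is an $x$ with $\xi(x)=*$ such that $a_0\geq a_1$, where $a_r=\mu(A^c\mid\xi_r)$, and $\xi_r$ is $\xi$ with the value $r$ at $x$. Write $p=p_{\xi,x}$. We have compatible exact sequences
$$0\to O_{\xi_0}\to O_\xi\to O_{\xi_1}\to0,\qquad0\to I_{A,\xi_0}\to I_{A,\xi}\to I_{A,\xi_1}\to0.$$
Let $U_0=U\cap O_{\xi_0}$, and let $U_1$ be the image of $U$ in $O_{\xi_1}$. Among the random polynomials, these depend only on $f_x$. Then $\dim U=\dim U_0+\dim U_1$, and
$$\dim(U\cap I_{A,\xi})\leq\dim(U_0\cap I_{A,\xi_0})+\dim(U_1\cap I_{A,\xi_1}).$$
Conditioning on $f_x$ and using the induction hypothesis,
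$$E\dim(U\cap I_{A,\xi})\leq\Big(a_0+\frac{j-1}k\Big)\dim U-(a_0-a_1)E\dim U_1.\tag 4.4$$

To estimate the last term, let $\rho(R)$ be the rank of $U\to O_\xi^{x,h_R}$, with $\rho(\emptyset)=0$. By the Chinese remainder theorem, the target is the direct sum of the $O_\xi^{x,X-c}$ over $c\in R$. So $\rho(R)$ is the codimension in $U$ of an intersection of kernels indexed by $R$, and $\rho$ is submodular. It follows that the average of $\rho$ over the sets of size $l$ is a concave function of $l$. By Proposition 3.2(b), this average is $\dim U$ at $l=m=\lfloor k/p\rfloor+1$, and $k\leq m\leq N$. Therefore
$$E\dim U_1\geq\frac km\dim U\geq\Big(p-\frac1k\Big)\dim U.$$
Since $a_0-p(a_0-a_1)=\mu(A^c\mid\xi)$, substitution in (4.4) gives (4.3). \qed
\enddemo

Next we need a substitute for the semicontinuity of the rank of a matrix. By a pencil we mean a family of morphisms $\Phi(t)=\Phi_0+t\Phi_1$, $t\in\Bbb C$, between two fixed objects of $\Cal A$.

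\proclaim{Proposition 4.2} Suppose that $J_1(t),\dots,J_r(t)\subset O$ are the images of pencils, and that each $\dim J_l(t)$ is independent of $t$. Then for every $t_0$,
$$\dim\bigcap_lJ_l(t)\leq\dim\bigcap_lJ_l(t_0)$$
for all but countably many $t\in\Bbb C$.
\endproclaim

\demo{Proof} We may take $t_0=0$. Let $\Phi_l(t):F_l\to O$ be the pencils, and put $F=O\oplus F_1\oplus\cdots\oplus F_r$. Define a pencil $\Psi(t):F\to O^r$ by letting its $l$th component be the identity on $O$, $\Phi_l(t)$ on $F_l$, and zero on the other summands. Its image contains $\bigoplus_lJ_l(t)$, with quotient $O/\bigcap_lJ_l(t)$. So
$$\rk\Psi(t)=\sum_l\dim J_l(t)+\dim O-\dim\bigcap_lJ_l(t),$$
and it suffices to show that $\rk\Psi(t)\geq\rk\Psi(0)$ with countably many exceptions.

Write $\Psi(t)=\Psi_0+t\Psi_1$. For a complex $m\times m$ matrix $T$, let $\Psi_T=\Psi_0\otimes I+\Psi_1\otimes T$. The rank of $\Psi_T$ depends only on the conjugacy class of $T$. It changes by at most $\dim F$ when a matrix of rank one is added to $T$. If $T$ is a nilpotent Jordan block, then $\Psi_T$ is block triangular, and its rank is at least $m\rk\Psi_0$. A diagonal matrix with distinct entries $t_1,\dots,t_m$ is conjugate to a companion matrix, which differs from a nilpotent Jordan block by a matrix of rank at most one. Hence
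$$\sum_{j=1}^m\big[\rk\Psi(0)-\rk\Psi(t_j)\big]\leq\dim F$$
for any distinct $t_1,\dots,t_m$. Only countably many $t$ can contribute a positive term. \qed
\enddemo

\demo{Proof of Theorem 1} First let $S=\{1,\dots,n\}$. Since $A\square B$ is increasing, it is enough to consider two events. By Proposition 2.2 we may assume that $\mu$ is strict. Fix $k$, and take any family $g$ of monic polynomials of degree $k$. Proposition 4.1, with $U=I_B(g)$, provides an $f$ such that
$$\dim(I_A(f)\cap I_B(g))\leq\mu(A^c)\mu(B^c)+\frac nk.$$
The polynomials $g^t=(1-t)f+tg$ are again monic of degree $k$. By (4.2), $I_A(f)\cap I_B(g^t)$ is an intersection of images of pencils, and these images have constant dimension by (4.1). Proposition 4.2 with $t_0=1$ shows that the last display remains true with $g^t$ in place of $g$, for all but countably many $t$. For these $t$,
$$\aligned\dim(I_A(f)+I_B(g^t))&\geq\mu(A^c)+\mu(B^c)-\mu(A^c)\mu(B^c)-\frac nk\\&=1-\mu(A)\mu(B)-\frac nk.\endaligned\tag 4.8$$

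For each $\eta\in A\square B$, choose a partition $\eta=K\cup K'$ with $K\in A$ and $K'\in B$, and put
$$J^\eta(t)=J_K(f)+J_{K'}(g^t).$$
Because $K$ and $K'$ are disjoint, this is the subobject $J_\eta$ formed from a single family of polynomials, namely the one that agrees with $f$ on $K$ and with $g^t$ elsewhere. Its dimension therefore does not depend on $t$. By (4.2), it contains both $I_A(f)$ and $I_B(g^t)$, and $\bigcap_\eta J^\eta(0)=I_{A\square B}(f)$. Proposition 4.2 with $t_0=0$ now gives
$$\dim(I_A(f)+I_B(g^t))\leq\dim\bigcap_{\eta\in A\square B}J^\eta(t)\leq1-\mu(A\square B)$$
for all but countably many $t$. Choose a $t$ for which both this and (4.8) hold. Then $\mu(A\square B)\leq\mu(A)\mu(B)+n/k$, and we let $k\to\infty$.

Now let $S$ be infinite, and take finite sets $S_l\uparrow S$. The set
$$G=\Big\{(\zeta_1,\dots,\zeta_m,\eta):\zeta_j\in A_j\text{ for all }j,\ \sum_j\zeta_j\leq\eta\Big\}$$
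is Borel, and its projection $\pi G$ on the last coordinate is $A_1\square\cdots\square A_m$. By Choquet's capacitability theorem (Theorem 30.13 of Kechris (1995)), $\mu(\pi G)$ is the supremum of $\mu(\pi H)$ over compact $H\subset G$. Given such an $H$, let $A_{j,l}$ be the set of configurations that dominate, on $S_l$, the $j$th coordinate of some point of $H$. These events are increasing and depend only on $S_l$. They decrease with $l$, and $\bigcap_lA_{j,l}\subset A_j$ by compactness. Since $\pi H\subset A_{1,l}\square\cdots\square A_{m,l}$, the finite case yields
$$\mu(\pi H)\leq\lim_{l\to\infty}\prod_j\mu(A_{j,l})\leq\prod_j\mu(A_j).\qed$$
\enddemo

\demo{Proof of Theorem 2} The distribution of $\eta_t$ is strong Rayleigh by Proposition 5.1 and Theorem 5.2 of Borcea, Br\"and\'en and Liggett (2009). Inequality (1.1) passes to weak limits, so $\mu_\alpha$ is strong Rayleigh as well. Now apply Theorem 1. \qed
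\enddemo

\heading 5. Construction of the stability conditions\endheading

It remains to prove Theorem 3.1. We use the following two results, which are Lemma 6.4 and Theorem 7.1 of Bridgeland (2007).

\medskip
(U) Two stability conditions that have the same charge, and are at distance less than $1$, are equal.

(D) Let $(Z,\Cal P)$ be a stability condition, and let $0<\epsilon<\frac1{10}$. If $W$ is linear and $|W(F)-Z(F)|<\sin(\pi\epsilon)|Z(F)|$ for all semistable $F$, then there is a stability condition with charge $W$ at distance less than $\epsilon$ from $(Z,\Cal P)$.
\medskip

Bridgeland's proof of (D) applies to $\epsilon<\epsilon_0$ whenever $\epsilon_0<\frac18$ and the categories $\Cal P(\phi-4\epsilon_0,\phi+4\epsilon_0)$ have finite length. The support property guarantees this for $\epsilon_0=\frac1{10}$, because the additive function $\re(e^{-i\pi\phi}Z)$ is bounded away from zero on their nonzero objects. The new condition also has the support property. Indeed, if $F$ is semistable for it, and $G_j$ are the Harder--Narasimhan factors of $F$ for $\Cal P$, then $|W(F)|\geq\cos(2\pi\epsilon)(1-\sin\pi\epsilon)\sum_j|Z(G_j)|$.

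We argue by induction on $n$. For $n=0$, modules are vector spaces, and we declare $\Bbb C$ to be semistable of phase $\phi_Z$. Assume from now on that Theorem 3.1 holds for $n-1$. The first step is to treat charges that are products in the last variable. The second is a comparison of these product conditions, which allows us to assemble a general condition from them, one phase at a time.

Singling out the last direction of the cube associates with each $F\in D_n$ two objects $F^0,F^1\in D_{n-1}$ and two morphisms $F^0\rightrightarrows F^1$. The functors $F\mapsto F^0$ and $F\mapsto F^1$ preserve triangles, and $F=0$ if $F^0=F^1=0$. Every pair of parallel morphisms in $D_{n-1}$ arises in this way, as one sees by representing the source by a bounded complex of projectives. There is also an exact sequence
$$\aligned\Hom(F^0,G^1[-1])^2&\to\Hom(F,G)\\&\to\Hom(F^0,G^0)\oplus\Hom(F^1,G^1)\to\Hom(F^0,G^1)^2,\endaligned\tag 5.1$$
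whose last map measures the failure of a pair of morphisms to commute with the two arrows. It comes from the standard resolution
$$0\to\big(0\rightrightarrows(F^0)^2\big)\to\big(F^0\rightrightarrows(F^0)^2\big)\oplus\big(0\rightrightarrows F^1\big)\to F\to0.$$

Fix $\delta=\frac1{100}$, and define $\omega\in\Omega_1$ by
$$\omega(\theta)=e^{-i\pi\delta}\cos\pi\theta+e^{i\pi\delta}\sin\pi\theta,\qquad\phi_\omega(0)=-\delta.$$
For $Y\in\Omega_{n-1}$, we then have $(Y\otimes\omega)(F)=e^{i\pi\delta}Y(F^0)+e^{-i\pi\delta}Y(F^1)$.

\proclaim{Proposition 5.1} There is a continuous family of stability conditions $\sigma_Y=(Y\otimes\omega,\Cal S_Y)$ on $D_n$, indexed by $Y\in\Omega_{n-1}$, such that replacing $Y$ by $e^{i\pi t}Y$ adds $t$ to all phases. If $M_1,\dots,M_n$ are standard, then their product is semistable for $\sigma_Y$, with phase
$$\phi_Y(\theta(M_1),\dots,\theta(M_{n-1}))+\phi_\omega(\theta(M_n)).$$
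\endproclaim

\demo{Proof} Let $\Cal Q_Y(\phi)$ consist of those $F$ for which $F^0,F^1\in\Cal P_Y(\phi)$. We claim that this defines a stability condition with charge $Y(F^0)+Y(F^1)$. Properties (iii) and (iv) are inherited from $\tau_Y$, and (i) follows from (5.1). For (ii), let $\phi$ be the largest phase that occurs in $F^0$ or $F^1$. Let $G^0\to F^0$ and $G^1\to F^1$ be their factors of phase $\phi$, one of which may be zero. The two arrows induce arrows $G^0\rightrightarrows G^1$, since $G^0$ has no nonzero morphism to the cone of $G^1\to F^1$. This gives an object $G\in\Cal Q_Y(\phi)$. By (5.1), there is a morphism $G\to F$ with the given components. The components of its cone are the remaining parts of $F^0$ and $F^1$, so the procedure can be repeated, and it ends after finitely many steps.

On the semistable objects of this condition, $Y\otimes\omega$ differs from the charge by a relative error of at most $\pi\delta<\sin(\pi/20)$. By (D) and (U), there is a unique stability condition $\sigma_Y$ with charge $Y\otimes\omega$ at distance less than $\frac1{20}$ from it. Uniqueness gives the statement about $e^{i\pi t}Y$. If $Y'\to Y$, then $\Cal Q_{Y'}\to\Cal Q_Y$ by the induction hypothesis. Also, (D) provides conditions with charge $Y'\otimes\omega$ that converge to $\sigma_Y$. These are eventually at distance less than $1$ from $\sigma_{Y'}$, and so they equal $\sigma_{Y'}$. This proves continuity.

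Now let $E=M_1\boxtimes\cdots\boxtimes M_{n-1}$ and $F=E\boxtimes M_n$, with $[M_n]=(b,a)$. After a rotation of $Y$, we may assume that $E\in\Cal P_Y(0)$. Then $F^0=E^a$, $F^1=E^b$ and $F\in\Cal Q_Y(0)$. Let $G$ be the top factor of $F$ for $\sigma_Y$. Both $G$ and the cone of $G\to F$ lie in $\Cal Q_Y(-\frac1{10},\frac1{10})$. Hence $G^0\subset E^a$ and $G^1\subset E^b$ are subobjects in the abelian category $\Cal P_Y(-\frac12,\frac12]$, and both arrows take $G^0$ into $G^1$. Since $E$ is semistable of phase $0$, $\im Y(G^0)\leq0$ and $\im Y(G^1)\leq0$.

The function $\rho=\re Y$ is additive and nonnegative on this category. We claim that
$$b\rho(G^0)\leq a\rho(G^1).\tag 5.2$$
If $M_n=C_h$, then $a=b$ and the first arrow is an isomorphism, so this is clear. If $M_n=L_j$, then $a=j$ and $b=j+1$. Filter $E\otimes V_j$ and $E\otimes V_{j+1}$ by degree in $X$. Let $G^0_l\subset E$ and $G^1_l\subset E$ be the graded pieces of $G^0$ and $G^1$ in degree $l$. Then $G^1_l$ contains both $G^0_l$ and $G^0_{l-1}$. Choose $l^*$ to maximize $\rho(G^0_l)$. Using the first inclusion for $l\leq l^*$ and the second for $l>l^*$ gives
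$$\rho(G^1)\geq\rho(G^0)+\rho(G^0_{l^*})\geq\Big(1+\frac1j\Big)\rho(G^0),$$
which is (5.2).

Put $W=Y\otimes\omega$. Since $W(F)=Y(E)(ae^{i\pi\delta}+be^{-i\pi\delta})$ and $Y(E)>0$,
$$\align\frac{\im\big[W(G)\overline{W(F)}\big]}{Y(E)}={}&\big[b\rho(G^0)-a\rho(G^1)\big]\sin2\pi\delta\\&+(a+b\cos2\pi\delta)\im Y(G^0)+(b+a\cos2\pi\delta)\im Y(G^1)\leq0.\endalign$$
All phases of $F$ lie in $(-\frac1{20},\frac1{20})$. If $F$ had more than one factor, the left side would be positive. So $F$ is semistable, and its phase is $\phi_\omega(\theta(M_n))$. \qed
\enddemo

The next result is the key to the construction. The hypothesis can be viewed as saying that the real polynomials $\im(Y\otimes\omega)$ and $\im(Y'\otimes\omega)$ interlace.

\proclaim{Proposition 5.2} If $Y,Y'\in\Omega_{n-1}$ satisfy $0<\phi_Y-\phi_{Y'}<1$ on $\Bbb R^{n-1}$, then
$$\Cal S_Y(\leq0)\subset\Cal S_{Y'}(<0).$$
\endproclaim

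\demo{Proof} Take a nonzero $F\in\Cal S_Y(\leq0)$. The function $\phi_Y-\phi_{Y'}$ is continuous and periodic. So the hypothesis is unaffected when $Y$ is replaced by $e^{-i\pi\epsilon}Y$ for a small $\epsilon>0$, and we may assume that $F\in\Cal S_Y(<0)$. For $0\leq s,t\leq1$, put
$$Y_{s,t}=(\cos\pi t)Y+(\sin\pi t)\big[(1-s)(-iY)+sY'\big].$$
Since $\im(Y'(\theta)/Y(\theta))<0$, the ratio $Y_{s,t}(\theta)/Y(\theta)$ lies in the open lower half plane for $0<t<1$. Taking its argument in $[-\pi,0]$ makes $Y_{s,t}$ a continuous family in $\Omega_{n-1}$, with
$$Y_{s,0}=Y,\qquad Y_{s,1}=e^{-i\pi}Y,\qquad Y_{0,t}=e^{-i\pi t}Y,\qquad Y_{1,1/2}=Y'.$$
Let $\lambda(s,t)$ be the top phase of $F$ for $\sigma_{Y_{s,t}}$. It is continuous, and it is negative on the three sides $t=0$, $t=1$ and $s=0$ of the square. We will show that it is negative everywhere.

If not, let $s_0>0$ be the smallest $s$ for which $\max_t\lambda(s,t)\geq0$. Then $\lambda(s_0,t)\leq0$ for all $t$. Let $t_0\in(0,1)$ be the smallest zero of $\lambda(s_0,\cdot)$. Consider the triangle $G\to F\to F'$, where $G$ is the top factor of $F$ at $(s_0,t_0)$. At that point, $G$ has phase $0$ and all phases of $F'$ are negative. So at $(s_0,t)$, with $t$ close to $t_0$, the phases of $G$ lie in $(-\frac12,\frac12)$ and those of $F'[-1]$ are less than $-\frac12$. The triangle $F'[-1]\to G\to F$ then shows that $\phi^+(G)\leq\lambda(s_0,t)$. Therefore
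$$\beta(t)=\im(Y_{s_0,t}\otimes\omega)(G)$$
is nonpositive near $t_0$, and is strictly negative just to the left of $t_0$. Also $\beta(t_0)=0$. But $\beta$ is a linear combination of $\cos\pi t$ and $\sin\pi t$, so it changes sign at each of its zeros unless it vanishes identically. This is a contradiction. \qed
\enddemo

\demo{Proof of Theorem 3.1} Fix $Z\in\Omega_n$, and write $\theta=(\theta',\theta_n)$. For $t\in\Bbb R$, let $\psi_t(\theta')$ be the unique solution of $\phi_Z(\theta',\psi_t(\theta'))=t$. Since $e^{i\pi\delta}$ and $e^{-i\pi\delta}$ are linearly independent over $\Bbb R$, there is a unique complex functional $Y_t$ on $\Cal K_{n-1}$ such that
$$\im(Y_t\otimes\omega)=\im(e^{-i\pi t}Z).\tag 5.3$$
As a function of $\theta_n$, the right side changes sign from negative to positive at $\psi_t(\theta')$. Hence $Y_t(\theta')\omega(\psi_t(\theta'))>0$. Also $\psi_t(\theta'+1_x)=\psi_t(\theta')-1$. It follows that $Y_t$ is admissible, with phase function
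$$\phi_{Y_t}=-\phi_\omega\circ\psi_t.\tag 5.4$$
It depends continuously on $t$, and $Y_{t+1}=e^{-i\pi}Y_t$.

Write $\Cal S_t$ for $\Cal S_{Y_t}$. If $t<t'<t+1$, then $\psi_t<\psi_{t'}<\psi_t+1$, so that $0<\phi_{Y_t}-\phi_{Y_{t'}}<1$. Applying Proposition 5.2, several times if necessary, and then taking orthogonals, we get
$$\Cal S_t(\leq0)\subset\Cal S_{t'}(<0)\quad\text{and}\quad\Cal S_{t'}(\geq0)\subset\Cal S_t(>0)\qquad\text{for all }t<t'.\tag 5.5$$
Now define
$$\Cal P_Z(t)=\Cal S_t(0).$$
Property (i) follows from (5.5) and the relation $Y_{t+1}=e^{-i\pi}Y_t$.

To prove (ii), let $F\neq0$. Its top phase for $\Cal S_t$ is continuous in $t$, and decreases by one when $t$ increases by one. By (5.5), it has a unique zero $t(F)$, and it is positive before $t(F)$ and negative after. Starting from $F_0=F$, and for as long as $F_j\neq0$, put $t_j=t(F_j)$ and form the triangle $G_j\to F_j\to F_{j+1}$, where $G_j$ is the top factor of $F_j$ for $\Cal S_{t_j}$. Then $G_j\in\Cal P_Z(t_j)$, and the $t_j$ are strictly decreasing. We must show that this stops.

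Choose $t_*$ so that $F\in\Cal S_{t_*}(>0)$. If $F_j$ is a nonzero object of $\Cal S_{t_*}(>0)$, then $t_j>t_*$. So $G_j\in\Cal S_{t_*}(>0)$ by (5.5), and hence $F_{j+1}\in\Cal S_{t_*}(>0)$. Thus, if the procedure did not stop, $t_j$ would decrease to a finite limit $t_\infty$. By continuity, for large $j$ we would have
$$G_j\in\Cal S_{t_\infty}(-\tfrac14,\tfrac14),\qquad F_j\in\Cal S_{t_\infty}(<\tfrac14).$$
Let $H$ be the zeroth cohomology functor for the heart $\Cal S_{t_\infty}(-\frac12,\frac12]$. For large $j$, the sequences
$$0\to G_j\to H(F_j)\to H(F_{j+1})\to0$$
are exact. The real part of $Y_{t_\infty}\otimes\omega$ is nonnegative on this heart. By the support property, it is bounded away from zero on the $G_j$. So its values on $H(F_j)$ would tend to $-\infty$, which is impossible. This proves (ii). It also shows that $\phi^+(F)=t(F)$, so that
$$\Cal P_Z(\leq t)=\Cal S_t(\leq0),\qquad\Cal P_Z(<t)=\Cal S_t(<0).\tag 5.6$$

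For (iii), let $F$ be a nonzero object of $\Cal P_Z(t)$. By (5.3), $e^{-i\pi t}Z(F)$ is real. For $t'$ slightly larger than $t$, (5.5) and continuity give $F\in\Cal S_{t'}(-1,0)$. Hence $\im(e^{-i\pi t'}Z(F))<0$, and so $e^{-i\pi t}Z(F)>0$.

For (iv), let $c=\min_\theta|Z(\theta)|$, and let $\ell$ be a real functional on $\Cal K_n$ of norm less than $c$. Then $Z'=Z+e^{i\pi t}\ell$ is admissible, with $|\phi_{Z'}-\phi_Z|<\frac12$. It gives rise to the same $\psi_t$ and the same $Y_t$ as $Z$ does, so $\Cal P_{Z'}(t)=\Cal P_Z(t)$. Applying (iii) to $Z'$, we find that $|Z(F)|+\ell(F)>0$ for every nonzero $F\in\Cal P_Z(t)$. Since $\ell$ is arbitrary, $|Z(F)|\geq c\|[F]\|$. Thus $\tau_Z=(Z,\Cal P_Z)$ is a stability condition.

Next suppose that $Z,Z'\in\Omega_n$ and $|\phi_Z-\phi_{Z'}|<\epsilon<\frac12$ everywhere. With primes denoting the quantities built from $Z'$, we have $\psi_t<\psi'_{t+\epsilon}<\psi_t+1$. By (5.4), (5.6) and Proposition 5.2,
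$$\Cal P_Z(\leq t)\subset\Cal P_{Z'}(<t+\epsilon)$$
for every $t$. The same is true with $Z$ and $Z'$ interchanged. These inclusions and their orthogonals show that the distance from $\tau_Z$ to $\tau_{Z'}$ is at most $\epsilon$. So the family is continuous.

Part (a) of the theorem is immediate from the definition. For part (b), let $\theta=(\theta(M_1),\dots,\theta(M_n))$ and $t=\phi_Z(\theta)$. Then $\psi_t(\theta')=\theta_n$, so $\phi_{Y_t}(\theta')+\phi_\omega(\theta_n)=0$ by (5.4). Proposition 5.1 now shows that $M_1\boxtimes\cdots\boxtimes M_n$ belongs to $\Cal S_t(0)=\Cal P_Z(t)$. This completes the induction. \qed
\enddemo

\bigskip
\centerline{\bf REFERENCES}
\bigskip

\ref\by I. Benjamini, R. Lyons, Y. Peres and O. Schramm\paper Uniform spanning forests\jour Ann. Probab.\vol 29\yr 2001\pages 1--65\endref

\ref\by J. van den Berg and A. Gandolfi\paper BK-type inequalities and generalized random-cluster representations\jour Probab. Theory Related Fields\vol 157\yr 2013\pages 157--181\endref

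\ref\by J. van den Berg and J. Jonasson\paper A BK inequality for randomly drawn subsets of fixed size\jour Probab. Theory Related Fields\vol 154\yr 2012\pages 835--844\endref

\ref\by J. van den Berg and H. Kesten\paper Inequalities with applications to percolation and reliability\jour J. Appl. Probab.\vol 22\yr 1985\pages 556--569\endref

\ref\by J. Borcea, P. Br\"and\'en and T. M. Liggett\paper Negative dependence and the geometry of polynomials\jour J. Amer. Math. Soc.\vol 22\yr 2009\pages 521--567\endref

\ref\by P. Br\"and\'en\paper Polynomials with the half-plane property and matroid theory\jour Adv. Math.\vol 216\yr 2007\pages 302--320\endref

\ref\by P. Br\"and\'en\paper Obstructions to determinantal representability\jour Adv. Math.\vol 226\yr 2011\pages 1202--1212\endref

\ref\by T. Bridgeland\paper Stability conditions on triangulated categories\jour Ann. of Math.\vol 166\yr 2007\pages 317--345\endref

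\ref\by J. Collins and A. Polishchuk\paper Gluing stability conditions\jour Adv. Theor. Math. Phys.\vol 14\yr 2010\pages 563--607\endref

\ref\by T. Feder and M. Mihail\paper Balanced matroids\inbook Proceedings of the 24th Annual ACM Symposium on Theory of Computing\yr 1992\pages 26--38\endref

\ref\by A. Goldman\paper A note related to the CS decomposition and the BK inequality for discrete determinantal processes\paperinfo arXiv:1905.03579\yr 2019\endref

\ref\by J. Jonasson\paper The BK inequality for pivotal sampling a.k.a. the Srinivasan sampling process\jour Electron. Commun. Probab.\vol 18\yr 2013\pages no. 35, 1--6\endref

\ref\by A. S. Kechris\book Classical Descriptive Set Theory\publ Springer-Verlag\yr 1995\endref

\ref\by C. Li\paper A real reduction of stability conditions\paperinfo preprint\yr 2025\endref

\ref\by T. M. Liggett\book Interacting Particle Systems\publ Springer-Verlag\yr 1985\endref

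\ref\by T. M. Liggett\paper Distributional limits for the symmetric exclusion process\jour Stochastic Process. Appl.\vol 119\yr 2009\pages 1--15\endref

\ref\by Y. Liu\paper Stability conditions on product varieties\jour J. Reine Angew. Math.\vol 770\yr 2021\pages 135--157\endref

\ref\by R. Lyons\paper Determinantal probability measures\jour Publ. Math. Inst. Hautes \'Etudes Sci.\vol 98\yr 2003\pages 167--212\endref

\ref\by K. Markstr\"om\paper Closure properties and negatively associated measures violating the van den Berg--Kesten inequality\jour Electron. Commun. Probab.\vol 15\yr 2010\pages 449--456\endref

\ref\by F. Merkl and S. W. W. Rolles\paper Perturbation analysis of the van den Berg Kesten inequality for determinantal probability measures\jour Electron. J. Probab.\vol 18\yr 2013\pages no. 92, 1--20\endref

\ref\by D. Reimer\paper Proof of the van den Berg--Kesten conjecture\jour Combin. Probab. Comput.\vol 9\yr 2000\pages 27--32\endref

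\ref\by D. G. Wagner and Y. Wei\paper A criterion for the half-plane property\jour Discrete Math.\vol 309\yr 2009\pages 1385--1390\endref

\end
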